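\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\widehat{\mathbb{C}}}
\newcommand{\Fa}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\Gamma_{\alpha}}
\newcommand{\Pru}{\noindent\emph{Proof. }}
\newcommand{\fin}{$\quad_{\blacksquare}$\medskip}

\begin{document}
\title{On the classification of Fatou components for Fibered Holomorphic Transformations}
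\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the Fatou components of analytic fibered rational maps over an arbitrary irrational rotation. Each component is eventually mapped to an attracting basin, a parabolic domain, a Siegel tube or a Herman tube, with invariant curves in the role of periodic points. The main point is the non-recurrent case. We prove that the limit sets are closed indifferent invariant curves whose fibered rotation number is in resonance with the base. Under the Brjuno condition the limit curve is unique and has finitely many petals. Every cycle of attracting or parabolic components contains a critical point.
\end{abstract}

\section{Introduction}

The stable dynamics of a rational map is described by a few classical theorems (see \cite{MIL}). Every Fatou component is eventually periodic \cite{SUL}. A periodic component is an attracting basin, a parabolic basin or a rotation domain. Attracting and parabolic cycles attract critical points. In two complex variables much less is true, or known. Wandering components exist \cite{ABDPR}. Recurrent components were classified by J.E.Forn\ae ss and N.Sibony \cite{FS}, but invariant components whose orbits tend to the boundary are harder to describe. M.Lyubich and H.Peters \cite{LP} classified them for moderately dissipative H\'enon maps, and partly for endomorphisms of the projective plane when the limit set is assumed to be unique.

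In this work we consider holomorphic transformations
\begin{eqnarray*}
F:\A\times\PP&\longrightarrow&\A\times\PP\\
(\theta,z)&\longmapsto&\big(\theta+\alpha,f_\theta(z)\big),
\end{eqnarray*}
where $\alpha$ is irrational, $\A=\{\theta\in\C/\Z\ |\ y_-<\mathrm{Im}\,\theta<y_+\}$ with $-\infty\le y_-<y_+\le+\infty$, and the rational maps $f_\theta$ have degree $d\ge2$. We call $F$ a \emph{fibered rational map}. The global theory of fibered polynomials was started by O.Sester \cite{SES} and M.Jonsson \cite{JON}. Since $F$ has no periodic points, M.Ponce developed a local theory in which invariant curves take their place. He studied the dynamics near such a curve \cite{P1}, the persistence of indifferent curves with a given fibered rotation number \cite{P2}, and the petals of parabolic curves \cite{P3}. Curves which close up only after several turns appear in \cite{P4,DOM}.

This theory starts from a given curve. Periodic points solve algebraic equations, but an invariant curve solves a functional equation with small divisors, and it is not clear that there are enough curves to account for the global dynamics. We prove that on the Fatou set there are. Apart from the analogues of Herman rings, \emph{every periodic Fatou component is attached to a closed attracting or indifferent curve}. There is no smallness hypothesis, no hypothesis on the critical orbits and no arithmetical condition. We also prove the fibered versions of Fatou's snail lemma and of his theorem on critical points. When $\alpha$ is a Brjuno number, the non-recurrent invariant components are basins of petals, as in dimension one.

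Our setting includes polynomial skew products of $\C^2$ over a Siegel disc. H.Peters and J.Raissy \cite{PR} described their Fatou components near the central fiber, when $\alpha$ is Brjuno and all critical points of that fiber lie in attracting or parabolic basins. Non-recurrent components with a punctured limit set were constructed in \cite{BFP}. Recently Z.Ye \cite{YE} obtained no-wandering theorems for elliptic polynomial skew products by a hyperbolic area method. Thus our contribution is not eventual periodicity, but the description of the periodic components. For this we need a finer recurrence property, since a limit set could a priori spiral over the base without ever closing up. We deduce it from a dimension count modelled on Sullivan's, and eventual periodicity comes out along the way.

One question is left open. When $\alpha$ is not Brjuno, we do not know whether a parabolic domain can have more than one limit curve.

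\section{Definitions and normal forms}

\subsection{Arithmetical conditions}\label{arith}

Let $\|x\|$ be the distance from $x$ to $\Z$, let $\ga(N)=\max_{0<n\le N}\|n\alpha\|^{-1}$, and let $q_s$ be the denominators of the continued fraction of $\alpha$. The function $\ga$ increases only at the integers $q_s$, and $\ga(q_s)\le2q_{s+1}$. The \emph{Brjuno condition} $\alpha\in\B$ is either of the equivalent conditions (see \cite[\S2]{P2})
\[
\sum_N\frac{\log\ga(N)}{N^2}<\infty,\qquad\sum_s\frac{\log q_{s+1}}{q_s}<\infty .
\]
Below, \emph{annulus} means a connected union of circles $\T_y=\{\mathrm{Im}\,\theta=y\}\subset\C/\Z$ with non-empty interior. If $\alpha\in\B$ then $\log\ga(N)=o(N)$. Hence, for $\phi$ holomorphic with zero mean on an open annulus, the cohomological equation $\psi(\theta+\alpha)-\psi(\theta)=\phi(\theta)$ has a holomorphic solution on the same annulus.

\subsection{Fatou components}

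We write $F^n(\theta,z)=(\theta+n\alpha,f^n_\theta(z))$ and $z_n(\theta,z)=f^n_\theta(z)$. The \emph{Fatou set} $\Fa$ is the largest open subset of $\A\times\PP$ on which $(z_n)$ is a normal family of functions of two variables. A \emph{vertical component} is a connected component of a slice $\Fa\cap(\{\theta\}\times\PP)$. As $F$ is open and proper, $\Fa$ is completely invariant, Fatou components are mapped onto Fatou components, and vertical components are mapped properly onto vertical components. A \emph{critical point} is a point $(\theta,z)$ with $Df_\theta(z)=0$.

A \emph{limit map} on a Fatou component $\Omega$ is a locally uniform limit $h=\lim F^{n_j}$ with $n_j\to\infty$. It has the form $h(\theta,z)=(\theta+s,g(\theta,z))$ with $s$ real. It is \emph{degenerate} if $g$ is constant on each vertical component. Otherwise $h$ is a local biholomorphism on a dense open subset of $\Omega$.

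Given integers $k,M\ge1$ and $\hat\alpha$ with $M\hat\alpha\equiv k\alpha\pmod 1$, the map
\[
\hat F(\theta,z)=\big(\theta+\hat\alpha,f^k_{M\theta}(z)\big)
\]
is called an \emph{unfolding} of $F$. It is a lift of $F^k$ by the covering $(\theta,z)\mapsto(M\theta,z)$, and its Fatou set is the preimage of $\Fa$. Since $\Gamma_{\hat\alpha}(N)\le M\ga(kN)$, unfolding preserves the Brjuno condition.

\subsection{Invariant curves}

An \emph{invariant curve} is a holomorphic map $u:A\to\PP$ on an open annulus $A\subset\A$ with $u(\theta+\alpha)=f_\theta(u(\theta))$. We identify it with its graph. Two invariant curves over $A$ which meet do so along an orbit, hence coincide. A \emph{periodic curve} is an invariant curve of an unfolding.

Write $u=P/Q$ with $P,Q$ holomorphic and without common zeros, and choose holomorphic $P_1,Q_1$ with $PP_1+QQ_1=1$. The change of coordinates $z\mapsto(Qz-P)/(P_1z+Q_1)$ moves $u$ to the zero section. We refer to this as \emph{putting $u=0$}. We then let
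\[
a(\theta)=\partial_zf_\theta(0),\qquad\chi(y)=\int_{\T_y}\log|a(\theta)|\,d\theta .
\]
By Jensen's formula $\chi$ is convex, or identically $-\infty$. If $\chi\equiv0$, then $a$ has no zeros and has degree zero.

\begin{defi}
The curve is \emph{attracting} if $\chi<0$ everywhere and \emph{indifferent} if $\chi\equiv0$. An indifferent curve has the \emph{fibered rotation number}
\[
\beta=\frac1{2\pi i}\int_{\T_y}\log a(\theta)\,d\theta\in\R .
\]
It is \emph{resonant} if $\beta\in\Q+\alpha\Q$. It is \emph{parabolic of order $\nu\ge1$} if, after an unfolding and a fibered holomorphic change of coordinates near the curve,
\begin{equation}\label{normal}
f_\theta(z)=z-z^{\nu+1}+O(z^{\nu+2}).
\end{equation}
\end{defi}
A change of coordinates modifies $\beta$ by an element of $\Z+\alpha\Z$, so resonance is intrinsic. For the normal form (\ref{normal}), the function $Z=1/(\nu z^\nu)$ satisfies
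\begin{equation}\label{transl}
Z\circ F=Z+1+o(1)\qquad(z\to0)
\end{equation}
uniformly over compact annuli. Over such an annulus, the $\nu$ components of $\{\mathrm{Re}\,Z>C\}$, with $C$ large, are the \emph{attracting petals}.

\section{Statement of the result}

\begin{theo}\label{teo}
Let $F$ be a fibered rational map of degree $d\ge2$ over an irrational rotation. Every Fatou component is eventually mapped onto a periodic one. Let $\Omega$ be a periodic component. After replacing $F$ by an unfolding and $\Omega$ by a lift, $\Omega$ is invariant, it projects onto an annulus $A$, and exactly one of the following holds.
\begin{enumerate}
\item \emph{(Attracting basin.)} All orbits in $\Omega$ converge to an attracting invariant curve $u:A\to\PP$ contained in $\Omega$.
\item \emph{(Parabolic domain.)} Every limit map sends $\Omega$ onto an invariant curve $u:A\to\PP$ which lies in $\partial\Omega$ and is indifferent and resonant.
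\item \emph{(Siegel tube.)} The closure of the iterates is a compact group of automorphisms of $\Omega$, and $\Omega$ contains an indifferent periodic curve.
\item \emph{(Herman tube.)} The closure of the iterates is a compact group of automorphisms of $\Omega$, its orbits are finite unions of real $2$-tori, and all vertical components of $\Omega$ are doubly connected.
\end{enumerate}
In cases 1 and 2, $\Omega$ contains a critical point.

If $\alpha\in\B$, then in case 2 the curve $u$ does not depend on the limit map and is parabolic of some finite order $\nu$. Every orbit in $\Omega$ converges to $u$ through the attracting petals, at a distance comparable to $n^{-1/\nu}$.
\end{theo}
All four cases already occur for products $(\theta+\alpha,f(z))$.

\paragraph{Plan of the proof.} Sections \ref{analysis} and \ref{lemas} contain preliminaries. In Section \ref{count} we show that the vertical components along a wandering open set must capture critical points infinitely often. As each fiber has at most $2d-2$ critical points, orbits return to their own vertical components after an arbitrarily small horizontal shift. In Section \ref{curves} we use two such returns, first to close up the limit sets and then to obtain the resonance. Section \ref{rot} treats rotation domains. The Brjuno condition enters only in Section \ref{kam}, through a Newton algorithm. Section \ref{poly} specializes the theorem to polynomials.

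\section{Some results on analysis}\label{analysis}

On $\PP$ we use the spherical metric of diameter $\pi$, and $\varrho_U$ denotes the distance to the boundary of a domain $U$. Hyperbolic metrics have curvature $-1$. The constants $C_1,C_2$ are universal.

\subsection{Quasiconformal vector fields}

We recall some standard facts (see \cite{AHL} and \cite[Appendix A]{MCM}). For a bounded Beltrami differential $\mu$ on $\PP$ there is a unique continuous vector field $v_\mu$ which vanishes at $0,1,\infty$ and satisfies $\bar\partial v_\mu=\mu$. It is linear in $\mu$. If $\|\mu\|_\infty\le1$, its length satisfies
\begin{equation}\label{modulus}
|v_\mu|\le C_1,\qquad\big||v_\mu|(z)-|v_\mu|(z')\big|\le C_1\tau\log\frac1\tau\quad\text{if }\ \mathrm{dist}(z,z')\le\tau\le\frac13 .
\end{equation}
If $f$ is rational of degree $d$, then
\begin{equation}\label{section}
v_\mu\circ f-Df\cdot v_{f^*\mu}
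\end{equation}
is a holomorphic section of $f^*T\PP$. These sections form a space of dimension $2d+1$. The next lemma is a quantitative form of Ahlfors' mollifier argument \cite{AHL}.

\begin{lema}\label{mollifier}
Let $q$ be an integrable holomorphic quadratic differential on a domain $U\ne\PP$. If $\|\mu\|_\infty\le1$ and $|v_\mu|\le\eps\le1/9$ on $\partial U$, then
\[
\Big|\int_U\mu\,q\Big|\le C_2\int_{U\cap\{\varrho_U\le\sqrt\eps\}}|q| .
\]
\end{lema}
\Pru Let $\omega$ be $0$ where $\varrho_U\le\eps$, $1$ where $\varrho_U\ge\sqrt\eps$, and $2\log(\varrho_U/\eps)/\log(1/\eps)$ in between. It is Lipschitz with compact support in $U$, so
\[
\int_U\mu\,q=\int_U(1-\omega)\mu\,q-\int_U\bar\partial\omega\;v_\mu\,q .
\]
In the intermediate zone $|\nabla\omega|\le2/(\varrho_U\log(1/\eps))$, while (\ref{modulus}) gives $|v_\mu|\le(1+C_1)\varrho_U\log(1/\eps)$\fin

\subsection{Hyperbolic geometry}

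\begin{lema}\label{koebe}
Let $f$ be an $L$-Lipschitz rational map of degree at least $2$ which is injective on a simply connected domain $U$. Then $U$ is conformally a disc, and its hyperbolic density is at least $c/\varrho_U$, where $c>0$ depends only on $L$.
\end{lema}
\Pru We have $f(\PP\setminus U)=\PP$, so $\PP\setminus U$ has diameter at least $\pi/L$. Given $z\in U$, let $b$ be a nearest boundary point and choose $b'\notin U$ with $\mathrm{dist}(b,b')\ge\pi/(2L)$. Then $\mathrm{dist}(z,b')\ge\pi/(4L)$. Rotate $b'$ to infinity and apply Koebe's $1/4$ theorem\fin

\begin{lema}\label{expansion}
Given $\rho,R_0,K>0$ there is $R$ with the following property. For every finite $\rho$-separated subset $P$ of the hyperbolic plane, the $R$-neighborhood of $P$ contains an $R_0$-separated set with at least $K\,\#P$ points.
\end{lema}
\Pru Let $S(t)$ be the area of the $t$-neighborhood of $P$, and $s(t)$ the area of a ball of radius $t$. In the hyperbolic plane perimeter exceeds area, so $S'\ge S$. Hence $S(R)\ge e^{R-\rho/2}s(\rho/2)\,\#P$. A maximal $R_0$-separated subset of the $R$-neighborhood has at least $S(R)/s(R_0)$ points\fin

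\section{Two technical lemmas}\label{lemas}

The first lemma compares normality in one and in two variables. It is a Hartogs type argument.

\begin{lema}\label{hartogs}
For Lebesgue almost every $\theta\in\A$, the one-variable family $(f^n_\theta)$ is not normal near any boundary point of a vertical component over $\theta$.
\end{lema}
\Pru Let $D$ be a disc in one of the two standard charts, with rational radius and rational center $z_D$. Let $E_D$ be the Borel set of those $\theta$ such that $(\theta,z_D)\in\Fa$ and $\mathrm{diam}f^n_\theta(D)\le1/10$ for all $n$. We claim that $\{\theta_0\}\times\frac13D\subset\Fa$ whenever $\theta_0\in E_D$ is a density point of $E_D$.

Choose the coordinate so that $D=\D$. Compose $z_n$ with a rotation of the sphere to get $g_n$ with $g_n(\theta_0,0)=0$. By equicontinuity at $(\theta_0,0)$ there is $r\in(0,1)$ such that $|g_n|\le1$ on $D(\theta_0,r)\times D(0,r)$ and on $(E_D\cap D(\theta_0,r))\times\D$. Write $g_n=\sum_kg_{n,k}(\theta)z^k$. Then $|g_{n,k}|\le r^{-k}$ on $D(\theta_0,r)$, and $|g_{n,k}|\le1$ at the points of $E_D$ in that disc. For $s$ small and $|\theta-\theta_0|<s$, the submean inequality on $D(\theta,s)$ gives
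\[
\log|g_{n,k}(\theta)|\le k\log\frac1r\cdot\frac{\mathrm{area}\big(D(\theta_0,2s)\setminus E_D\big)}{\pi s^2}\le k\log2 .
\]
So the $g_n$ are uniformly bounded on $D(\theta_0,s)\times\frac13\D$, and the claim follows.

Almost every $\theta$ is a density point of all the sets $E_D$ which contain it. Suppose that for such a $\theta$ the family $(f^n_\theta)$ is normal near a boundary point $b$ of a vertical component $U$. We can choose $D$ with $z_D\in U$, $b\in\frac13D$ and $\theta\in E_D$. Then $(\theta,b)\in\Fa$, which is absurd\fin

We call $\theta$ \emph{regular} if the conclusion of the lemma holds at $\theta+n\alpha$ for all $n\ge0$. The second lemma is I.N.Baker's argument (see \cite[Appendix F]{MIL}).

\begin{lema}\label{baker}
Let $U_0$ be a vertical component over a regular $\theta$, and let $U_n=f^n_\theta(U_0)$. Assume that no $U_n$ contains a critical point and that all limit functions of $(f^n_\theta)$ on $U_0$ are constant. Then every $U_n$ is simply connected and $f^n_\theta:U_0\to U_n$ is a biholomorphism.
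\end{lema}
\Pru The maps $U_n\to U_{n+1}$ are coverings, and the hypotheses pass to each $U_n$. So it is enough to show that a non-constant loop $\gamma\subset U_0$ has a contractible image $\gamma_n\subset U_n$. The diameter of $\gamma_n$ tends to $0$. For large $n$ let $O_n$ be the large component of $\PP\setminus\gamma_n$, and let $K_n=\PP\setminus O_n$. This is a continuum whose diameter tends to $0$.

The maps $f_{\theta+n\alpha}$ are open and uniformly Lipschitz. Hence the image of $K_n$ is small and has its boundary in $\gamma_{n+1}$, so it is contained in $K_{n+1}$. Thus the family $(f^j_{\theta+n\alpha})_j$ is normal near every point of $K_n$. Since $\theta$ is regular, $K_n\subset U_n$. As $K_n$ is a continuum with connected complement, $\gamma_n$ is contractible in $U_n$\fin

\section{A counting process}\label{count}

\subsection{Wandering sets and critical points}

An open set is \emph{wandering} if its forward images are pairwise disjoint. These images may all lie in the same Fatou component.

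\begin{prop}\label{key}
Let $B\subset\Fa$ be a wandering open set. For almost every $p\in B$, the vertical component of $F^n(p)$ contains a critical point for infinitely many $n$.
\end{prop}
The proof starts from Sullivan's dimension count, in the infinitesimal form given by C.McMullen. A long piece of a base orbit imposes $2d+1$ linear conditions per unit of time. We use Lemma \ref{expansion} to produce more deformations than that.
\medskip

\Pru We may assume that $B$ is connected and lies over a compact annulus $X$. All limit maps on the Fatou component of $B$ are degenerate. Otherwise, by Rouch\'e's theorem, infinitely many images of $B$ would contain a common point.

The points whose vertical component contains a critical point form an open set. Suppose that the statement fails. Replacing $B$ by one of its images and using Fubini's theorem, we find a point $z_0$ and a compact set $E\subset X$ of positive area with the following properties. Every $\theta\in E$ is regular, $E\times D(z_0,r)\subset B$ for some $r>0$, and neither the vertical component $U(\theta)$ of $(\theta,z_0)$ nor any of its images contains a critical point.

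By Lemma \ref{baker}, $U=U(\theta)$ is simply connected and all the $f^n_\theta$ are injective on it. Let $d_U$ be its hyperbolic distance. Lemma \ref{koebe} gives $c,\rho>0$, independent of $\theta\in E$, such that for $z\in U$
\begin{equation}\label{geom}
d_U(z_0,z)<\rho\ \Longrightarrow\ (\theta,z)\in B,\qquad\quad\varrho_U(z)\ge r\,e^{-d_U(z_0,z)/c}.
\end{equation}

\paragraph{The choice of the constants.} Fix $R_0$ so large that every automorphism of $\D$ which moves $0$ by a hyperbolic distance at least $R_0$ sends $\{|\zeta|<1/2\}$ into $\{|\zeta|^2>15/16\}$. Let $\kappa=\mathrm{area}(E)/(2\,\mathrm{area}(X))$, take $K>2(2d+1)/\kappa$, and let $R$ be given by Lemma \ref{expansion}. By (\ref{geom}) there is $\eps\in(0,1/9)$ such that
\begin{equation}\label{smallarea}
\mathrm{area}\ \varphi^{-1}\{\varrho_U\le\sqrt\eps\}<\frac1{2C_2}
\end{equation}
for all $\theta\in E$ and all Riemann maps $\varphi:\D\to U=U(\theta)$ with $d_U(z_0,\varphi(0))\le R$. Here the area is Euclidean.

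Choose $\tau\le1/3$ with $C_1\tau\log(1/\tau)\le\eps/2$, and cover $\PP$ by finitely many open discs of diameter at most $\tau$. Consider the discs of the cover on which the derivatives $|Df^j_\theta|$, $j\ge0$, are not uniformly bounded. Let $\ell(\theta)$ be the least integer such that each of them contains a point where $|Df^j_\theta|>2C_1/\eps$ for some $j\le\ell(\theta)$. This function is finite and measurable. Fix an integer $T\ge1$ such that $E'=\{\theta\in E\ |\ \ell(\theta)\le T\}$ has at least half the area of $E$.

The rotation preserves area on $X$. By averaging, there is an orbit $\theta_n=\theta_0+n\alpha$ for which $I=\{0\le t<T\ |\ \theta_t\in E'\}$ has at least $\kappa T$ elements.

\paragraph{The deformations.} The points $b_t=F^{2T-t}(\theta_t,z_0)$, $t\in I$, lie in the fiber over $\theta_{2T}$. Their vertical components are simply connected. By (\ref{geom}), the hyperbolic ball of radius $\rho$ about $b_t$ lies in $F^{2T-t}(B)$. Since $B$ is wandering, the $b_t$ are distinct, and those in a common vertical component are $\rho$-separated. We apply Lemma \ref{expansion} in each of these components. We get a finite set $Y$ which is $R_0$-separated in each component, lies within hyperbolic distance $R$ of the $b_t$, and satisfies
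\begin{equation}\label{many}
\#Y\ge K\kappa T>2T(2d+1).
\end{equation}
For $y\in Y$ let $\varphi_y$ be a Riemann map of its vertical component with $\varphi_y(0)=y$. Let $\nu_y$ be the image under $\varphi_y$ of $\mathbf 1_{\{|\zeta|<1/2\}}\,d\bar\zeta/d\zeta$, extended by zero. The $\nu_y$ have disjoint supports. For $(c_y)\in\C^Y$ and $0\le n\le2T$ put
\[
\mu_n=\big(f^{2T-n}_{\theta_n}\big)^*\sum_{y\in Y}c_y\nu_y,\qquad v_n=v_{\mu_n}.
\]
By (\ref{section}), each of the $2T$ equations
\begin{equation}\label{equivariant}
v_{n+1}\circ f_{\theta_n}=Df_{\theta_n}\cdot v_n,\qquad0\le n<2T,
\end{equation}
amounts to $2d+1$ linear conditions on $(c_y)$. By (\ref{many}) there is a common solution with $\max|c_y|=1$. Then $\|\mu_n\|_\infty\le1$ for all $n$.

\paragraph{The contradiction.} Take $y$ with $|c_y|=1$, and $t\in I$ with $b_t$ at distance at most $R$ from $y$. Let $U=U(\theta_t)$, let $\varphi=(f^{2T-t}_{\theta_t}|_U)^{-1}\circ\varphi_y$, and let $q=\varphi_*(d\zeta^2)$. On $\{|\zeta|^2\le15/16\}$ the differential $\varphi^*\mu_t$ equals $c_y\varphi_y^*\nu_y$. Therefore
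\[
\Big|\int_U\mu_t\,q\Big|\ge\frac\pi4-\frac\pi{16}>\frac12 .
\]
On the other hand, (\ref{equivariant}) and (\ref{modulus}) give $|Df^j_{\theta_t}|\,|v_t|\le C_1$ for $j\le T$. As $\theta_t$ is regular, each point of $\partial U$ lies in a disc of our cover on which the derivatives are unbounded. Since $\ell(\theta_t)\le T$, this disc contains a point where $|v_t|\le\eps/2$. By (\ref{modulus}), $|v_t|\le\eps$ on $\partial U$. Now Lemma \ref{mollifier} and (\ref{smallarea}) give $|\int_U\mu_t\,q|<1/2$\fin

\subsection{Returns}

A \emph{box} is a set $V\times D$ with compact closure in $\Fa$, where $D$ is a disc and $V$ is an open square of side less than $1/2$, parallel to the axes. We regard $V$ as a subset of $\C$ and denote the center of the box by $(\theta_0,z_0)$. A \emph{return} of the box is a pair $(k,\eta)$, with $k\ge1$ and $\eta\equiv k\alpha\pmod1$, such that
\begin{equation}\label{return}
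F^{n+k}(\theta,z_0)\ \text{ and }\ F^n(\theta+\eta,z_0)\ \text{ lie in the same vertical component}
\end{equation}
for some $n\ge0$ and some $\theta\in V\cap(V-\eta)$. Note that $\eta$ is real and non-zero. Property (\ref{return}) persists if we increase $n$ or move $\theta$ slightly.

\begin{prop}\label{returns}
Every box has two returns $(k,\eta)$ and $(k',\eta')$ such that $|\eta|+|\eta'|$ is less than half the side of $V$, and $k'\eta-k\eta'$ is a non-zero integer.
\end{prop}
\Pru Suppose that a box has no return. Then no vertical component meets two different images of the box, and in particular the box is wandering. Let $V_n$ be the set of $\theta\in V$ for which the vertical component of $F^n(\theta,z_0)$ contains a critical point. A point of the base belongs to at most $2d-2$ of the sets $V_n+n\alpha$, so $\sum\mathrm{area}(V_n)<\infty$. By the Borel--Cantelli lemma this contradicts Proposition \ref{key}.

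Applying this to smaller concentric boxes, we get returns with $|\eta|$ arbitrarily small. Choose two small ones with $|\eta'|<|\eta|/k$. Then the integer $k'\eta-k\eta'$ is not zero\fin

By (\ref{return}), every Fatou component is eventually periodic. Passing to an iterate, consider an invariant component $\Omega$. Its projection is open, connected and invariant under the rotation, so it is an annulus $A$.

Take a box in $\Omega$ with center $p$, and two returns as above with a common $n$. By (\ref{return}) there is a path in $\Omega$ from $F^n(p)$ to $F^{n+k}(p)$ along which $\int d\theta=\eta$. Its images under iterates of $F^k$ join $F^n(p)$ to $F^{n+kk'}(p)$, with $\int d\theta=k'\eta$. The second return joins the same two points with $\int d\theta=k\eta'$. Hence the periods of $d\theta$ on loops of $\Omega$ form a group $M\Z$ with $M\ge1$.

Thus $\theta/M$ has a continuous determination $\Omega\to\C/\Z$, and $F$ increases it by a constant $\hat\alpha$. This identifies $\Omega$ with an invariant component of an unfolding. \emph{From now on we assume that $\Omega$ is invariant and that $M=1$.} We denote by $\HH$ the set of limit maps on $\Omega$. It is compact, and $F\circ h=h\circ F\in\HH$ for every $h\in\HH$.

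\section{The limit curves}\label{curves}

In this Section we assume that all limit maps on $\Omega$ are degenerate.

\subsection{Closing up the limit sets}

\begin{prop}\label{closing}
Every $h\in\HH$ has the form $h(\theta,z)=(\theta+s,u_h(\theta+s))$, where $u_h:A\to\PP$ is an invariant curve. The set $\UU=\{u_h\ |\ h\in\HH\}$ is compact and connected.
\end{prop}
\Pru Write $h=(\theta+s,g)$. For $p=(\theta_0,z_0)\in\Omega$ let $\tilde h(p)$ be the germ at $\theta_0+s$ of $u(\theta)=g(\theta-s,z_0)$. As $h$ is degenerate, $\tilde h$ is a continuous map from $\Omega$ to the space of germ functions with values in $\PP$, holomorphic at points of $\C/\Z$.

We first show that $u$ extends to a periodic function on a horizontal strip of $\C$. Take a box centered at $p$ and two returns from Proposition \ref{returns}, with a common $n$. We can write $h=h'\circ F^n$ with $h'\in\HH$. Since $h'$ is constant on vertical components, (\ref{return}) gives $F^k\circ h(\theta,z_0)=h(\theta+\eta,z_0)$ on an open set of $\theta$. The same holds for $(k',\eta')$. By the identity theorem,
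\[
u(\theta+\eta)=f^k_\theta\big(u(\theta)\big),\qquad u(\theta+\eta')=f^{k'}_\theta\big(u(\theta)\big)
\]
wherever the arguments lie in $V+s$. The first equation extends $u$ to the half-strip $V+s+\R_+\eta$, and the second remains valid there by analytic continuation. Far inside the half-strip we obtain
\[
u(\theta+k'\eta)=f^{kk'}_\theta\big(u(\theta)\big)=u(\theta+k\eta').
\]
So $u$ has the non-zero integer period $k'\eta-k\eta'$.

Extend $u$ to a maximal horizontal strip $\Sigma$, and let $M'$ be its least positive integer period. The germs of $u$ form an open subset of the space of germs, homeomorphic to $\Sigma/M'\Z$. Two subsets of this kind are equal or disjoint. Since $\Omega$ is connected, $\tilde h(\Omega)$ lies in one of them. Hence the function $\theta+s$ on $\Omega$ lifts to $\C/M'\Z$, and $M=1$ forces $M'=1$. This gives the formula for $h$. The relation $h\circ F=F\circ h$ says that $u_h$ is invariant.

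The map $h\mapsto u_h$ is continuous, so $\UU$ is compact. Also $u_{F\circ h}=u_h$. If $\UU$ were disconnected, $\HH$ would split into two disjoint non-empty compact sets, each stable under $h\mapsto F\circ h$. The sequence $F^n$ approaches $\HH$, so by continuity it would eventually stay near one of them. It would then not accumulate on the other\fin

\begin{prop}\label{types}
Either $\Omega$ is an attracting basin, or every $u\in\UU$ is indifferent and lies in $\partial\Omega$. If $\UU$ has more than one element, then all its elements are resonant.
\end{prop}
\Pru Suppose first that $\UU=\{u\}$, and put $u=0$. Then $z_n\to0$ on $\Omega$. Let $\T_y\subset A$ be a circle on which $a$ has no zeros, and take $p\in\Omega$ over $\T_y$ whose orbit avoids the curve. By unique ergodicity $\frac1n\log|z_n(p)|\to\chi(y)$, so $\chi(y)\le0$. Unless $a\equiv0$, such circles are dense. By convexity, either $\chi<0$ everywhere or $\chi\equiv0$.

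Assume $\chi<0$. Unique ergodicity, applied to $\log(|a|+\eps)$ with $\eps$ small, shows that on each circle $|\partial_zf^n_\theta(0)|<1/2$ for some $n$. So the curve lies in $\Fa$. As it lies in $\overline\Omega$, it lies in $\Omega$, and $\Omega$ is an attracting basin.

Suppose now that $\UU$ is a non-degenerate continuum. Fix $u\in\UU$ and put $u=0$. On any compact annulus, the curves $w\in\UU\setminus\{u\}$ close to $u$ have no zeros or poles, and
\[
\frac{w(\theta+\alpha)}{w(\theta)}=\frac{f_\theta(w(\theta))}{w(\theta)}\longrightarrow a(\theta)\qquad\text{uniformly as }w\to u .
\]
The logarithm of the left side has mean $2\pi i\,l(w)\alpha$ modulo $2\pi i\Z$, where $l(w)$ is the degree of $w$. By Hurwitz's theorem $a$ has no zeros. Hence $u$ is indifferent and $l(w)\alpha\to\beta\pmod1$. By the boundary bumping theorem \cite[Chapter V]{NAD}, every neighborhood of $u$ contains a connected subset of $\UU\setminus\{u\}$ which accumulates on $u$. The degree is constant on such a set, so $\beta\in\Z+\alpha\Z$.

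Finally let $u\in\UU$ be indifferent, and put $u=0$. If a point of $u$ were in $\Omega$, then by minimality so would be the whole circle of $u$ through it. All limit maps being degenerate, $\partial_zf^n_\theta(0)$ would tend to $0$ uniformly on this circle. This contradicts $\chi=0$\fin

\subsection{Critical points}

\begin{lema}\label{box}
Assume that no curve of $\UU$ contains a critical point. Let $X\subset A$ be a compact annulus, let $\Lambda$ be the union over $X$ of the curves of $\UU$, and let $\NN$ be a neighborhood of $\Lambda$ in $X\times\PP$. Then $\Omega$ contains a wandering box which lies in $\NN$ together with all its images.
\end{lema}
\Pru The curves are invariant and disjoint, so $F$ is injective on the compact set $\Lambda$. It is locally injective at each point of $\Lambda$. Shrinking $\NN$, we may assume that $F$ is injective on $\NN$.

By Proposition \ref{types} there is $p\in\Omega$, over the interior of $X$, whose orbit avoids $\Lambda$. The images of a small neighborhood of $p$ tend uniformly to $\Lambda$. Replacing $p$ by an iterate, we get a box $B$ centered at $p$ with $\overline B\cap\Lambda=\emptyset$ and $F^k(B)\subset\NN$ for all $k\ge0$. Then $F^k(B)\cap B=\emptyset$ for large $k$. As $p$ is not periodic, this holds for all $k\ge1$ after shrinking $B$. By injectivity $B$ is wandering\fin

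\begin{coro}\label{critical}
The component $\Omega$ contains a critical point.
\end{coro}
\Pru Indifferent curves contain no critical points, and an attracting limit curve lies in $\Omega$. So either we are done, or Lemma \ref{box} applies and we conclude by Proposition \ref{key}\fin

\subsection{A fibered snail lemma}

\begin{prop}\label{snail}
If $\UU=\{u\}$ and $u$ is indifferent, then $u$ is resonant.
\end{prop}
\Pru Put $u=0$. The functions $z_n$ do not vanish on $\Omega$ and tend to $0$. Choose a tube $\NN=X\times D(0,r)$ on which $F$ is injective and $f_\theta(z)=z\,e^{b(\theta,z)}$ with $b$ holomorphic. Write
\[
b(\theta,0)=2\pi i\beta+G'(\theta)
\]
with $G$ holomorphic and $1$-periodic. Let $B=V\times D$ be given by Lemma \ref{box}.

\paragraph{First part: the images of $B$ become thin.} On $\NN$ we use the volume $d\,\mathrm{area}(\theta)\,d\,\mathrm{area}(z)/|z|^2$. The real part of $b(\cdot,0)$ has zero mean on each circle, so $\log|z_n|=o(n)$ uniformly on $B$. The images of $B$ are disjoint, hence
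\[
\sum_{n<N}\int_B\Big|\frac{\partial_zz_n}{z_n}\Big|^2=\mathrm{vol}\Big(\bigcup_{n<N}F^n(B)\Big)=o(N).
\]
There is therefore an infinite set $\mathcal S$ of integers along which $\partial_zz_n/z_n\to0$ locally uniformly on $B$.

\paragraph{Second part: each return gives a cohomological equation.} On $V$ define $\phi_n(\theta)=\log z_n(\theta,z_0)$, choosing the branches so that $\phi_{n+1}=\phi_n+b\circ F^n(\cdot,z_0)$. For a return $(k,\eta)$ put
\[
\psi_n(\theta)=\phi_{n+k}(\theta)-\phi_n(\theta+\eta),\qquad\theta\in V\cap(V-\eta).
\]
Let $\theta^*$ and $n^*$ satisfy (\ref{return}), and let $\gamma$ be a vertical path in $\Omega$ from $F^{n^*}(\theta^*+\eta,z_0)$ to $F^{n^*+k}(\theta^*,z_0)$. Increasing $n^*$, we may assume that a connected vertical neighborhood $W$ of $\gamma$ and all its images lie in $\NN$.

On $W$ the functions $z_j$ are univalent and omit $0$. By Koebe's theorem their logarithmic derivatives are locally bounded. For $j=n-n^*$ with $n\in\mathcal S$, these derivatives tend to $0$ near the starting point of $\gamma$, hence on $W$ by Vitali's theorem. So $\int_\gamma d\log z_{n-n^*}\to0$ along $\mathcal S$.

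The difference $\psi_n(\theta^*)-\int_\gamma d\log z_{n-n^*}$ belongs to $2\pi i\Z$. It does not depend on $n\ge n^*$, because both terms increase by the variation of $b$ along $F^{n-n^*}(\gamma)$ when $n$ increases by one. Thus $\psi_n(\theta^*)\to2\pi im$ along $\mathcal S$, for some integer $m$.

Since $B$ is wandering, the functions $\psi_n$ omit $2\pi i\Z$. By the theorems of Montel and Hurwitz, $\psi_n\to2\pi im$ locally uniformly on the whole rectangle $V\cap(V-\eta)$. Along $\mathcal S$ this reads
\begin{equation}\label{coh}
\phi_n(\theta+\eta)-\phi_n(\theta)=2\pi i(k\beta-m)+\sum_{j<k}G'\big(\theta+(n+j)\alpha\big)+o(1).
\end{equation}

\paragraph{Third part: comparison of two returns.} Take the two returns of Proposition \ref{returns}, with their integers $m$ and $m'$. We have the identity
\[
\int_{\theta_0}^{\theta_0+\eta'}\big(\phi_n(\theta+\eta)-\phi_n(\theta)\big)d\theta=\int_{\theta_0}^{\theta_0+\eta}\big(\phi_n(\theta+\eta')-\phi_n(\theta)\big)d\theta ,
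\]
and we insert (\ref{coh}) on both sides. Write $G_j=G(\theta_0+(n+j)\alpha)$. Since $\eta'\equiv k'\alpha$, the terms in $G$ on the left add up to $\sum_{j<k}(G_{j+k'}-G_j)$. This sum is symmetric in $k$ and $k'$, so it cancels with the one on the right. In the limit $(k\beta-m)\eta'=(k'\beta-m')\eta$, that is,
\[
(k\eta'-k'\eta)\,\beta=m\eta'-m'\eta\in\Z+\alpha\Z .
\]
The factor $k\eta'-k'\eta$ is a non-zero integer\fin

\section{Rotation domains}\label{rot}

We now assume that some limit map is not degenerate. The argument is of the classical type going back to H.Cartan (compare \cite{FS}).

\begin{prop}\label{rotation}
The component $\Omega$ is a Siegel tube or a Herman tube.
\end{prop}
\Pru Let $h=\lim F^{n_j}$ be any non-degenerate limit map, and let $W\subset\Omega$ be an open set on which $h$ is a biholomorphism. By Rouch\'e's theorem $h(W)\subset\Omega$. We may assume that $n_{j+1}-n_j\to\infty$. Every limit of $F^{n_{j+1}-n_j}$ is the identity on $h(W)$, hence on $\Omega$. So $\mathrm{id}\in\HH$, and $\HH$ is the closure of the iterates.

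Choose $l_j\to\infty$ with $F^{l_j+n_j}\to\mathrm{id}$. Then $F^{l_j}\circ h\to\mathrm{id}$ on $W$, and on $\Omega$ by compactness of $\HH$. Consequently $h$ is injective, $h(\Omega)\subset\Omega$, and $h'\circ h=\mathrm{id}$ for some $h'\in\HH$.

Non-degeneracy is an open condition, so $\mathrm{id}$ has a compact neighborhood $\mathcal O$ in $\HH$ made of non-degenerate maps. We have just seen that each $h\in\mathcal O$ has an image $F^l\circ h$, $l\ge1$, in the interior of $\mathcal O$. By compactness we can take $l\le N$ for a fixed $N$. So the sequence $F^n$ visits $\mathcal O$ with bounded gaps, and $\HH=\bigcup_{l\le N}F^l\circ\mathcal O$. Hence all limit maps are non-degenerate, and $\HH$ is a compact abelian group of automorphisms of $\Omega$.

A compact group of diffeomorphisms of a connected manifold is a Lie group acting smoothly \cite{BM}. So the identity component $\HH^0$ is a torus, and it contains an iterate $F^k$. The translation $s$ on the base is a homomorphism of $\HH^0$ onto $\R/\Z$. Let $\mathcal K$ be the identity component of its kernel.

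Suppose that $\mathcal K$ fixes a point $p$. Then $\HH^0p$ is a closed orbit of a holomorphic vector field whose first component is $\partial_\theta$. So it is the graph of a periodic function, which extends holomorphically to a strip. It is invariant under $F^k$, and thus defines a periodic curve in $\Omega$. By compactness of $\HH$, the vertical derivatives of the iterates along this curve are locally bounded above and below. So the curve is indifferent.

Suppose that $\mathcal K$ has no fixed point. It preserves each vertical component, and this component is hyperbolic because $f_\theta$ is injective on it. A hyperbolic surface with a non-discrete automorphism group is a disc, a punctured disc or a ring. The disc is excluded, since a compact group of its automorphisms has a fixed point. So the vertical components are doubly connected, the orbits of $\mathcal K$ are circles, and those of $\HH^0$ are $2$-tori\fin

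The four cases exclude each other. This proves Theorem \ref{teo} except for its last paragraph.

\section{An iterative process and the end of the proof}\label{kam}

\begin{prop}\label{dichotomy}
Let $\alpha\in\B$. A resonant indifferent invariant curve is either parabolic of finite order or contained in the Fatou set.
\end{prop}
The principle that formal linearizability implies convergence is due to A.Brjuno and H.R\"ussmann (see \cite{RUS}). For the formal reduction in the fibered setting see \cite{P3,PR}. We include a proof over an annulus. It uses counterterms which depend on a parameter, as in \cite{EFK}.
\medskip

\Pru Put $u=0$, and write $\phi^+=\phi(\cdot+\alpha)$. If $m\beta\equiv l\alpha\pmod1$, take the unfolding with $k=M=m$ and $\hat\alpha=\alpha$. Its fibered rotation number is $l\alpha$. By Section \ref{arith}, its multiplier is $a=e^{2\pi il\alpha+b^+-b}$ with $b$ holomorphic. After the change $z\mapsto e^{-2\pi il\theta-b(\theta)}z$ we have
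\[
f_\theta(z)=z+\xi(\theta,z),\qquad\xi=\sum_{k\ge2}\xi_k(\theta)z^k .
\]
A change $z\mapsto z+h(\theta)z^k$ replaces the first non-zero coefficient $\xi_k$ by its mean value. If this mean is not zero, a rescaling gives (\ref{normal}). Otherwise we go on to the next order. If we never stop, we obtain a formal series $\hat u(\theta,c)=c+\sum_{k\ge2}\hat u_k(\theta)c^k$ with
\begin{equation}\label{formal}
\hat u^+=\hat u+\xi(\cdot,\hat u).
\end{equation}
We show that in this case any given circle of the curve lies in $\Fa$. We may assume that it is $\T_0$.

\paragraph{The equations.} Let $[\phi]$ be the mean value of $\phi$, and let
\[
\|\phi\|_\rho=\sum_n|\hat\phi(n)|e^{2\pi|n|\rho}.
\]
This is an algebra norm. Fix $\delta,r>0$ with $\sum\|\xi_k\|_\delta r^k<\infty$. The unknown is $x=(u,\varphi,\lambda_0,\lambda_1)$, where $u,\varphi$ are functions and $\lambda_0,\lambda_1\in\C$. With $J=1+\xi_z(\cdot,u)+\lambda_1$, we want to cancel
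\[
E_0=u+\xi(\cdot,u)+\lambda_0+\lambda_1u-u^+,\qquad E_1=\log J+\varphi-\varphi^+ .
\]
We work on a small ball $\|x\|_\rho\le\tau$, with $\delta/2\le\rho\le\delta$. There $E=(E_0,E_1)$ is analytic, with second derivative bounded uniformly in $\rho$. Below, $C$ denotes constants which do not depend on $\rho$, $N$ or $x$.

Let $S_N\phi$ be the zero mean solution of $\psi^+-\psi=\sum_{0<|n|\le N}\hat\phi(n)e^{2\pi in\theta}$. With $\Gamma=\ga(N)$ we have
\begin{equation}\label{SN}
\|S_N\phi\|_\rho\le\Gamma\|\phi\|_\rho,\qquad\|S_N\phi\|_0\le C\|\phi\|_{\delta/2}.
\end{equation}

\paragraph{One step.} Assume $\|E(x)\|_\rho\le\eps$. We add to $x$ the correction $\Delta=(e^\varphi v,w,\ell_0,\ell_1)$ defined by
\begin{align*}
P&=e^{-\varphi^+}(E_0+\ell_0+\ell_1u),& v&=S_NP,\\
Q&=E_1+\big(\xi_{zz}(\cdot,u)e^\varphi v+\ell_1\big)/J,& w&=S_NQ,
\end{align*}
where the constants $\ell_0,\ell_1$ are determined by $[P]=[Q]=0$. By the second inequality in (\ref{SN}) and $S_N1=0$, this is a linear system with matrix $\mathrm{Id}+O(\tau)$ and right side $O(\eps)$. For $\tau$ small we get
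\[
|\ell_0|+|\ell_1|+\|P\|_\rho\le C\eps,\qquad\|v\|_\rho+\|Q\|_\rho\le C\Gamma\eps,\qquad\|\Delta\|_\rho\le C\Gamma^2\eps .
\]
Since $Je^\varphi=e^{E_1}e^{\varphi^+}$, we have
\begin{align*}
E_0+DE_0\,\Delta&=e^{\varphi^+}(P+v-v^+)+e^{\varphi^+}(e^{E_1}-1)v,\\
E_1+DE_1\,\Delta&=Q+w-w^+ .
\end{align*}
The functions $P+v-v^+$ and $Q+w-w^+$ are the Fourier tails of $P$ and $Q$ beyond the order $N$. Therefore, for a loss of width $\sigma$,
\begin{equation}\label{step}
\|E(x+\Delta)\|_{\rho-\sigma}\le C\Gamma^4\eps^2+C\Gamma\eps\,e^{-2\pi(N+1)\sigma}.
\end{equation}

\paragraph{Convergence of the method.} Let $\eps_0$ be small and $\eps_j=\eps_0^{(3/2)^j}$. Let $N_j$ be the largest integer with $\ga(N_j)\le\eps_j^{-1/10}$, and let $\sigma_j=\log(1/\eps_j)/(N_j+1)$. By (\ref{step}), the $j$-th step takes an error $\eps_j$ to an error at most $\eps_{j+1}$. Its correction has size at most $C\eps_j^{4/5}$.

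The integer $N_j+1$ is a denominator $q_s$, and $\log(1/\eps_j)<10\log(2q_{s+1})$. Grouping the indices $j$ with the same $s$ and summing a geometric progression, we obtain
\[
\sum_j\sigma_j\le30\sum_{q_s>N_0}\frac{\log(2q_{s+1})}{q_s}.
\]
As $\alpha\in\B$, this is less than $\delta/2$ when $\eps_0$ is small.

We start from $x=(c,0,0,0)$, where $c\in\C$ is so small that the error is at most $\eps_0$. The process stays in the ball and converges uniformly. Its limit $x(c)$ is holomorphic in $c$ and solves $E=0$ on $|\mathrm{Im}\,\theta|<\delta/2$. Each step preserves the relations $u=c+O(c^2)$, $\lambda_0=O(c^2)$ and $\varphi,\lambda_1=O(c)$.

\paragraph{The counterterms vanish.} A formal solution of $E=0$ in powers of $c$, without constant term, is determined by the two series $[u]$ and $[\varphi]$. Indeed, at each order the first equation determines the coefficients of $\lambda_0$ and $u-[u]$. The second then determines those of $\lambda_1$ and $\varphi-[\varphi]$.

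By (\ref{formal}) and its derivative in $c$, for any series $\gamma_1,\gamma_2$ without constant term,
\[
\big(\hat u(\cdot,\gamma_1(c)),\ \log\partial_c\hat u(\cdot,\gamma_1(c))+\gamma_2(c),\ 0,\ 0\big)
\]
is a formal solution. These solutions realize all values of $[u]$ and $[\varphi]$. Hence $\lambda_0(c)=\lambda_1(c)=0$. Thus $(\theta,c)\mapsto(\theta,u(\theta,c))$ conjugates $(\theta+\alpha,c)$ to $F$ near $\T_0\times\{0\}$, and this circle lies in $\Fa$\fin

\paragraph{End of the proof of Theorem \ref{teo}.} Let $\alpha\in\B$, let $\Omega$ be a parabolic domain and let $u\in\UU$. This curve is resonant and lies in $\partial\Omega$, hence outside $\Fa$. By Proposition \ref{dichotomy} it is parabolic of some order $\nu$. Another invariant curve close to $u$ would give a closed invariant circle on which $\mathrm{Re}\,Z$ is bounded. By (\ref{transl}) this is impossible. So $u$ is isolated in the connected set $\UU$, and $\UU=\{u\}$.

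Every orbit in $\Omega$ therefore converges to $u$ without meeting it. By (\ref{transl}), $Z\circ F^n/n\to1$ along the orbit, in the unfolding which gives (\ref{normal}). So the orbit enters the petals, and its distance to $u$ is comparable to $n^{-1/\nu}$\fin

\begin{rema}
Proposition \ref{dichotomy} fails for every $\alpha\notin\B$. The map $f_\theta(z)=z+e^{2\pi i\theta}z^2$ is conjugated by $x=e^{2\pi i\theta}z$ to the product of the rotation with $x\mapsto e^{2\pi i\alpha}(x+x^2)$. The zero section is formally linearizable, but it is not in the Fatou set, by J.-C.Yoccoz's theorem \cite{YOC}.
\end{rema}

\section{A version of the theorem for polynomial skew products}\label{poly}

Suppose that all the $f_\theta$ are polynomials of degree $d$. The curve $z=\infty$ is attracting. The complement of its basin is the set $K_F$ of points with bounded orbit, and it is bounded over each compact annulus.

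\begin{coro}\label{polyn}
Every component of the interior of $K_F$ is eventually mapped onto an attracting basin, a parabolic domain or a Siegel tube. In particular, if $F$ has no attracting or indifferent periodic curve besides $z=\infty$, then $K_F$ has empty interior. If no critical point lies in the interior of $K_F$, then only Siegel tubes occur.
\end{coro}
\Pru These components are the Fatou components outside the basin of infinity. A vertical loop in one of them remains in it over nearby values of $\theta$. By the maximum principle the $z_n$ are uniformly bounded inside the loop over these values. So vertical components are simply connected, and Herman tubes are excluded. The rest follows from Theorem \ref{teo}\fin

Finally, let $P(w,z)=(p(w),q(w,z))$ be a polynomial map of $\C^2$, where $q$ has degree $d\ge2$ in $z$ and constant leading coefficient. Let $\Delta$ be a periodic Siegel disc of $p$. In a linearizing coordinate $e^{2\pi i\theta}$ on $\Delta$ minus its center, an iterate of $P$ is a fibered polynomial. Removing the central fiber does not disconnect any domain, so we obtain the following.

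\begin{coro}
Corollary \ref{polyn} describes, off the central fiber, all Fatou components of $P$ with bounded orbits which lie over $\Delta$. If the rotation number of $\Delta$ is Brjuno, then each non-recurrent periodic one is attracted, through petals, by a single cycle of parabolic curves of finite order.
\end{coro}
The arithmetical hypothesis is automatic for a fixed Siegel disc of a quadratic polynomial \cite{YOC}. According to the recent preprint \cite{DLZ}, the Brjuno condition is necessary for Siegel discs of all non-linear polynomials. With that result, the last assertion holds whenever $\deg p\ge2$.

\end{document}
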